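# Optimal mixing and cutoff for the switch chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The switch chain is the standard Markov chain for sampling a simple graph with prescribed degrees. We show that its mixing time is $\Theta(m\log m)$, where $m$ is the number of edges and the constants are absolute, in two settings: $d$-regular graphs for every $d\le (n-1)/2$, and a class of heavy-tailed degree sequences containing all power laws with exponent greater than 2. When the maximum degree is $m^{o(1)}$, we prove cutoff at $\frac34 m\log m$. The main tool is an induction that turns a Bochner inequality into a log-Sobolev inequality.

## 1. Introduction

Let $\mathbf d=(d_1,\dots,d_n)$ be a graphical sequence of positive integers, with sum $M=2m$ and maximum $\Delta$. Following Gao and Greenhill [GG], let $J$ be the sum of the $\Delta$ largest degrees. Let $\Omega(\mathbf d)$ be the set of simple graphs with these degrees.

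The *switch chain* $P$ picks a uniformly random pair of vertex-disjoint edges and a uniformly random perfect matching of their four endpoints. It replaces the pair by the matching if the result is simple. Its stationary law $\mu$ is uniform. We write $t_{\rm mix}(\varepsilon)$ for its worst-case total variation mixing time.

### Previous results

Kannan, Tetali and Vempala [KTV] initiated the study of polynomial mixing. Cooper, Dyer and Greenhill [CDG] proved the bound $O(d^{24}n^9\log n)$ for $d$-regular graphs, and conjectured $O(n\log n)$ for fixed $d$. Polynomial bounds for stable sequences followed [AK, EGM+]. Gao and Greenhill [GG] proved $O(\Delta^{14}n^6M^{12}\log M)$ when $M>2J+18\Delta+56$, which covers power laws with exponent greater than 2. In 2026, Fu, Qin and Wang [FQW] proved polynomial mixing for all bipartite degree sequences. OpenAI [O] announced it for all graphical sequences, with the bound $2n^8$ for a version that proposes four vertices at a time.

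Much less is known about the true mixing time.

- For $d=1$, Diaconis and Holmes [DH] proved cutoff.
- For regular bipartite graphs, Tikhomirov and Youssef found the order of the spectral gap for $3\le d\le n^c$, with $c$ small [TY1], and the order of the mixing time for fixed $d$ [TY2].
- Robertson [R] recently proved the bound $O(\Delta^2m\log m)$ when $m\ge C\Delta^8$. This settles the conjecture of [CDG]. For regular graphs it requires $d=O(n^{1/7})$.

To our knowledge, the order of the mixing time was not known for regular graphs of growing degree or for power laws, and cutoff was not known even for cubic graphs.

### New results

In Theorems 1 and 2, $C$ is a sufficiently large absolute constant and $m\ge C$.

**Theorem 1 (optimal mixing).** *Suppose that either*

*(a) $\mathbf d$ is $d$-regular with $1\le d\le (n-1)/2$, or*

*(b) $M\ge CJ\log^4M$.*

*Then $t_{\rm mix}(1/4)\ge C^{-1}m\log m$, and $t_{\rm mix}(\varepsilon)\le Cm\log(m/\varepsilon)$ for all $\varepsilon\in(0,1)$.*

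**Theorem 2.** *If $M\ge CJ$, then the spectral gap of $P$ is $\frac{4}{3m}(1+O(J/M))$, and*
$$C^{-1}m\log m\le t_{\rm mix}(1/4)\le Cm\log^2m .$$

**Theorem 3 (cutoff).** *If $m\to\infty$ and $\Delta=m^{o(1)}$, then $t_{\rm mix}(\varepsilon)=(\frac34+o(1))\,m\log m$ for every fixed $\varepsilon\in(0,1)$.*

Power-law sequences with exponent greater than 2, in either sense of [GG, §§5.2–5.3], have $J\le M^{1-\Omega(1)}$ and $m=\Theta(n)$. They therefore mix in $\Theta(n\log n)$ steps. Condition (b) also holds whenever $\Delta\le\sqrt m/\log^3m$ and $m$ is large.

Complementation preserves switches. So for $d>(n-1)/2$ and $d^*=n-1-d\ge1$, the proof of (a) gives $t_{\rm mix}(1/4)=\Theta(d^2n\log n/d^*)$. This determines the order for every regular degree.

Some hypothesis on $\mathbf d$ is necessary. The degree sequence of a four-vertex path joined to a large clique has exactly two realizations, and mixing time $\Theta(m^2)$.

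### Method

We square the generator, as in the Bochner method for spectral gaps [BCDP], but keep the nonnegative term coming from disjoint switches. This term is a sum of Dirichlet forms of smaller instances. We use it to show that if a log-Sobolev inequality fails, then it fails by a larger amount in a smaller instance. Iterating gives a contradiction long before the instances become degenerate. (For Glauber dynamics, Miao and Yin [MY] obtain log-Sobolev inequalities from spectral information by a different route.)

A recursion in the style of Lee and Yau [LY] then removes a logarithm. Dense regular graphs need a separate argument, which exposes the vertices in random order.

## 2. Preliminaries

From now on $C,c>0$ are absolute constants that may change from line to line. Graphs are identified with their edge sets, and $1_e$ is the indicator of $e\in G$.

### 2.1 Continuous time and entropy

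A *switch* is a 4-cycle $s$ of $K_n$, viewed as a set of four pairs. It is *available* at $G$ if its pairs alternate between edges and non-edges of $G$. Put $sG=G\triangle s$ in that case, and $sG=G$ otherwise. Let
$$\ell_s\phi(G)=\phi(G)-\phi(sG),\qquad L=\sum_s\ell_s .$$
Each $\ell_s$ is self-adjoint, $\ell_s^2=2\ell_s$, and $\ell_s,\ell_{s'}$ commute if $s\cap s'=\emptyset$. We have $P=I-L/(3a)$, where $a=\frac{m^2}{2}(1+O(\Delta/m))$ is the number of pairs of disjoint edges.

Let $\mathrm{tv}(t)$ and $\mathrm{tv}_P(k)$ be the worst-case distances to $\mu$ for $e^{-tL}$ and $P^k$. For $k\ge1$,
$$\mathrm{tv}_P(k)\le 5k\;\mathrm{tv}\big(k/(9a)\big),\qquad \mathrm{tv}(t)\le \mathrm{tv}_P(k)+\Pr(\mathrm{Poisson}(3at)<k).\tag{1}$$
The second bound is immediate. For the first, write $P=\frac13I+\frac23Q$ with $Q$ stochastic, and let
$$h(z)=(\tfrac13+\tfrac23z)^ke^{2k(1-z)/9}.$$
On the unit circle, $|h|\le1$ and $|h'|\le3k$. By Parseval and Cauchy–Schwarz, the Taylor coefficients of $h$ have $\ell^1$ norm at most $5k$. Now use $P^k=e^{-kL/(9a)}h(Q)$.

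Norms and expectations refer to the uniform law unless stated otherwise. Put $\Psi(x,y)=(x-y)\log(x/y)$ and
$$\mathcal E(\phi)=\langle\phi,L\phi\rangle=\tfrac12\sum_s\|\ell_s\phi\|^2,\qquad \mathcal I(f)=\sum_{\{G,G'\}}\mu(G)\,\Psi(f(G),f(G')).$$
The last sum is over unordered pairs of graphs that differ by a switch. The function $\Psi$ is convex and homogeneous, hence subadditive, and $\Psi(x,y)\ge4(\sqrt x-\sqrt y)^2$.

Let $\operatorname{Ent}f=\mathbb E[f\log f]-\mathbb Ef\log\mathbb Ef$. We use the entropy inequality
$$\mathbb E[fX]\le\operatorname{Ent}f+\mathbb E[f]\log\mathbb Ee^X .\tag{2}$$
The density $f_t$ of the continuous-time chain satisfies $\frac{d}{dt}\operatorname{Ent}f_t=-\mathcal I(f_t)$.

By (1), the upper bound in Theorem 1 will follow from
$$\mathrm{tv}(t)\le CMe^{-cMt}\qquad(t\ge0).\tag{3}$$

### 2.2 Systems

Fix $\mathbf d$. A *system* $\Sigma=(\mathbf r,B)$ consists of integers $0\le r_v\le d_v$ and a graph $B$ of forbidden pairs with $\deg_B(v)\le2(d_v-r_v)$. Its state space $\Omega_\Sigma$, which we require to be nonempty, consists of the graphs with degrees $\mathbf r$ that are disjoint from $B$. Its *size* is $R=\sum r_v$, and $|\Omega_\Sigma|\le R^{R/2}$.

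We define $\mu,L,\mathcal E,\mathcal I$ for $\Sigma$ using the switches disjoint from $B$. The original chain is the system $(\mathbf d,\emptyset)$. The symbol $J$ always refers to $\mathbf d$. Conditioning on $e\in G$ gives a system of size $R-2$: delete $e$ from $G$ and add it to $B$.

For $G\in\Omega_\Sigma$, let $N^*(v)$ consist of $v$ and its neighbours in $G\cup B$. It has at most $3d_v$ elements, so its total degree is at most $3J$. An oriented edge of $G$ is *free from* a vertex set $W$ if neither endpoint lies in $\bigcup_{v\in W}N^*(v)$. Thus
$$\text{if }|W|\le6,\text{ all but at most }36J\text{ of the }R\text{ oriented edges are free from }W.\tag{4}$$

For a pair $e=uv$, write $r_e=r_ur_v$, $\ p_e=r_e/(R+r_e)$ and $\mu_e=\mathbb E1_e$. A sharper form of part (ii) below, for random graphs with given degrees, appears in [GO].

**Lemma 4.** *Let $R\ge100J$.*

*(i) Any two states are joined by at most $2R$ switches.*

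*(ii) For $e\notin B$, we have $p_e/2\le\mu_e\le2p_e$ and $1-\mu_e\ge R/(R+2r_e)\ge1/R$.*

*Proof.* (i) If $G\ne G'$, then $G\triangle G'$ contains a closed alternating trail $v_0v_1v_2\cdots$ with $v_0v_1\in G$. If its length is 4, it is an available switch, and we perform it. Otherwise choose $(x,y)$ free from $\{v_0,\dots,v_5\}$ and perform
$$\{v_0v_1,xy\}\to\{v_0y,v_1x\},\quad\{v_1x,v_2v_3\}\to\{v_1v_2,v_3x\},\quad\{v_3x,v_4v_5\}\to\{v_3v_4,v_5x\}.$$
In both cases $|G\cap G'|$ increases.

(ii) If $e\in G$, then between $R/2$ and $R$ switches remove $e$, by (4). If $e\notin G$, at most $r_e$ switches create it. Hence $\mu_eR/2\le(1-\mu_e)r_e$, which gives everything except the lower bound on $\mu_e$.

For that, suppose $uv\notin G$. Choose $x\in N(u)$, $y\in N(v)$, and $(z,w)$ free from $\{u,v,x,y\}$. Replace $ux,vy,zw$ by $uv,xz,yw$. There are at least $r_eR/2$ choices, and at most $R^2$ ways to reverse the operation. So $(1-\mu_e)r_eR/2\le\mu_eR^2$. ∎

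## 3. A Bochner inequality

Let $L^s=\sum_{s':\,s'\cap s=\emptyset}\ell_{s'}$.

**Lemma 5.** *In every system, every function $\phi$ satisfies*
$$\|L\phi\|^2\ \ge\ (R-CJ)\,\mathcal E(\phi)+\tfrac12\sum_s\langle\ell_s\phi,L^s\ell_s\phi\rangle .$$

*Proof.* Put $\psi_s=\ell_s\phi$ and expand $\|L\phi\|^2=\sum_{s,s'}\langle\psi_s,\psi_{s'}\rangle$. If $s\cap s'=\emptyset$, then $\langle\psi_s,\psi_{s'}\rangle=\frac12\langle\psi_s,\ell_{s'}\psi_s\rangle$. These pairs give the last term.

For the other pairs, fix $G$. Only available switches contribute at $G$. A *frame* is a copy $K$ of $K_{3,3}$ in $K_n\setminus B$ such that $G\cap K$ is a perfect matching of $K$. Call $(s,s')$ *good* if $s$ and $s'$ are distinct available switches in a common frame. That frame is unique, and then $s,s'$ share one edge of $G$ and no non-edge.

Let $s$ replace $uv,xy$ by $ux,vy$. Each oriented edge $(z,w)$ free from $\{u,v,x,y\}$ gives a frame with parts $\{u,y,w\}$ and $\{v,x,z\}$. This frame contains both $s$ and the switch replacing $uv,zw$ by $uz,vw$. By (4) and symmetry:

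- $s$ lies in at least $R-36J$ frames;
- all but $O(J)$ of the available switches sharing an edge of $G$ with $s$ form a good pair with $s$.

For available $s,s'$, define $\eta$ by
$$1[s\cap s'\ne\emptyset]=|(s\cap s')\setminus G|+1[(s,s')\text{ is good}]+\eta(s,s').$$
Then $\eta$ is symmetric and $|\eta|\le1$. It vanishes unless $s,s'$ share both non-edges, or share an edge without being good. So each row of $\eta$ has $O(J)$ nonzero entries.

Multiply by $\psi_s(G)\psi_{s'}(G)$, sum over $s,s'$, and average over $G$. The $\eta$ term is at least $-CJ\mathcal E(\phi)$. The first term is
$$\mathbb E\sum_{e\notin G}\Big(\sum_{s\ni e}\psi_s\Big)^2\ge0 .$$

It remains to treat good pairs. Fix $K$. The states for which $K$ is a frame split into classes of six, according to $G\setminus K$. On each class, $L_K=\sum_{s\subset K}\ell_s$ is the Laplacian of the transposition graph of $S_3$, whose eigenvalues are $0,3,6$. On that class,
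$$\sum_{s\ne s',\ s,s'\subset K}\ell_s\ell_{s'}=L_K^2-2L_K\succeq L_K .$$
Summing over $K$ shows that good pairs contribute at least $(R-36J)\mathcal E(\phi)$. ∎

Let $M\ge CJ$. Applying Lemma 5 to an eigenfunction, and using Lemma 4(i), shows that the gap of $L$ on $\Omega(\mathbf d)$ is at least $M-CJ$. If a pair $e$ contains a vertex of minimum degree, then $r_e\le J$. The test function $1_e$ then shows that the gap is at most $M/(1-\mu_e)\le M+2J$. This proves the gap formula in Theorem 2.

## 4. The log-Sobolev inequality

**Proposition 6.** *There is an absolute constant $C_0$ such that every system with $R\ge C_0J$ satisfies*
$$\operatorname{Ent}(\phi^2)\le\frac{C\log R}{R}\,\mathcal E(\phi)\qquad\text{for all }\phi .$$

For $\rho>0$, define the *defect*
$$\beta(\Sigma)=\max\{\rho\operatorname{Ent}(\phi^2)-\mathcal E(\phi):\ \mathbb E\phi^2=1\}.$$
Then $0\le\beta(\Sigma)\le\rho\log|\Omega_\Sigma|\le\rho R\log R$.

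**Lemma 7.** *Let $C_0$ be large, $R\ge C_0J/2$ and $\rho\le R$. If $\beta(\Sigma)>0$, then some system $\Sigma'$ of size $R-4$ satisfies*
$$\beta(\Sigma')\ge\beta(\Sigma)+R/2-C\rho\log R .$$

*Proof.* Write $\beta=\beta(\Sigma)$, and let $\phi\ge0$ be a maximizer. It is nonconstant, so $\mathcal E(\phi)>0$ by Lemma 4(i).

It is also strictly positive. Otherwise it vanishes at a state with a neighbour where it is positive. Raising the zero to $\epsilon$ lowers $\mathcal E$ by order $\epsilon$, while the entropy and the norm change by $O(\epsilon^2\log(1/\epsilon))$.

The Euler–Lagrange equation is therefore
$$L\phi=V\phi,\qquad V=\rho\log\phi^2-\beta .\tag{5}$$

*Step 1: regularity* (compare [TY2, SY]). Let $\Lambda$ be the maximum of $\log(\phi(G')/\phi(G))$ over adjacent states. Since $\max\phi\ge1$, Lemma 4(i) gives $\log\phi\ge-2R\Lambda$. By (5), at every $G$,
$$\sum_{G'\sim G}\frac{\phi(G')}{\phi(G)}\le R^2+\beta+4\rho R\Lambda .$$
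Hence $e^\Lambda\le R^2+R^3+4R^2\Lambda$, so $\Lambda\le C\log R$.

*Step 2: an upper bound on $\|L\phi\|^2$.* Put $\psi_s=\ell_s\phi$. By (5),
$$\|L\phi\|^2=\langle L\phi,V\phi\rangle=\tfrac12\sum_s\langle\psi_s,\ell_s(V\phi)\rangle .$$
We have
$$\ell_s(V\phi)(G)=V(G)\psi_s(G)+2\rho\,\phi(sG)\log\frac{\phi(G)}{\phi(sG)} .$$
If $|\log(x/y)|\le\Lambda$, then $y|\log(x/y)|\le(1+\Lambda)|x-y|$. Therefore
$$\|L\phi\|^2\le\tfrac12\sum_s\langle\psi_s,V\psi_s\rangle+C\rho\log R\;\mathcal E(\phi).\tag{6}$$

*Step 3: smaller systems.* The function $\psi_s$ is supported on at most two sets $\Omega'$, one for each alternating pattern on $s$. Each nonempty $\Omega'$ is a copy of the system $(\mathbf r-1_{V(s)},B\cup s)$, where $V(s)$ is the vertex set of $s$. This system has size $R-4$ and generator $L^s$.

Condition first on the two edges of the pattern and then on its two non-edges. Four applications of Lemma 4(ii) give $\mu(\Omega')\ge(4R)^{-4}$. So $\mathbb E'\phi^2\le(4R)^4$, where primes refer to $\Omega'$.

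Let $\beta^*$ be the largest defect of these systems. By (2) and the definition of the defect,
$$\rho\,\mathbb E'[\psi_s^2\log\phi^2]\le\rho\operatorname{Ent}'(\psi_s^2)+C\rho\log R\;\mathbb E'\psi_s^2\le\mathcal E'(\psi_s)+(\beta^*+C\rho\log R)\,\mathbb E'\psi_s^2 .$$
Thus
$$\langle\psi_s,V\psi_s\rangle\le\langle\psi_s,L^s\psi_s\rangle+(\beta^*-\beta+C\rho\log R)\|\psi_s\|^2 .$$
Insert this in (6) and compare with Lemma 5. The terms $\langle\psi_s,L^s\psi_s\rangle$ cancel exactly. Dividing by $\mathcal E(\phi)$ gives $R/2\le\beta^*-\beta+C\rho\log R$. ∎

*Proof of Proposition 6.* Take $\rho=c_1R/\log R$ with $c_1$ small, and suppose that $\beta(\Sigma)>0$. Apply Lemma 7 successively $\lfloor R/8\rfloor$ times, keeping $\rho$ fixed. All sizes lie in $[R/2,R]$, so each step increases the defect by at least $R/4-Cc_1R\ge R/8$. The final defect is at least $R^2/100$. But it is also at most $\rho R\log R=c_1R^2$, a contradiction. ∎

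Let $M\ge CJ$. The standard log-Sobolev bound [DS, Theorem 3.7], with the gap from Section 3, gives $\mathrm{tv}(t)\le\exp(C\log^2M-cMt)$. By (1), this proves the upper bound in Theorem 2.

## 5. Removing the logarithm

**Proposition 8.** *If $M\ge CJ\log^4M$, then $\operatorname{Ent}f\le\frac CM\,\mathcal I(f)$ for all $f>0$ on $\Omega(\mathbf d)$.*

By Pinsker's inequality, this gives (3) in case (b). The key step is to bound the information carried by single edges.

**Lemma 9.** *Consider a system with $R\ge C_1J\log^2R$, where $C_1$ is a large absolute constant. Let $\nu=f\mu$ be a probability law with $f>0$, and put $\nu_e=\mathbb E_\nu1_e$. Then*
$$F:=\sum_e\nu_e\log\frac{\nu_e}{\mu_e}\le\frac CR\,\mathcal I(f)+\frac12\operatorname{Ent}f .$$

*Proof.* Sums over $e$ range over pairs $e\notin B$ with $r_e>0$.

*Step 1: heavy pairs.* Let $\theta=\sqrt{J/R}$, so that $J\le\theta R$. Call a pair $e$ *heavy* if $r_e>\theta R$. Let $H(u)$ be the set of $x$ for which $ux$ is heavy.

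If $r_u\ge1$, then $|H(u)|<r_u$, because any $r_u$ of its members would have total degree greater than $J$. Hence
$$\sum_{x\in H(u)}r_x\le J,\qquad |H(u)|\le\frac{Jr_u}{\theta R}=\theta r_u .\tag{7}$$
In particular, there are at most $\theta R$ heavy ordered pairs. Call $xy$ *unusable* if $x=y$, or $xy\in B$, or $xy$ is heavy.

*Step 2: a flux identity.* Fix an orientation of each $e=uv$. For any subgraph $G$ of a state, define two increasing functions.

- $Z_e(G)$ counts the ordered pairs $(x,y)$ with $uv,xy\in G$ such that $ux\in G$, or $vy\in G$, or one of $ux,xy,vy$ is unusable.
- $Y_e(G)$ counts the ordered pairs $(x,y)$ with $ux,vy\in G$ such that $xy\in G$, or one of $ux,xy,vy$ is unusable.

By (7) and the bounds on $N^*$,
$$Z_e\le C\theta R\,1_e,\qquad Y_e\le\min\{r_e,\ 2\theta r_e+4J\}.\tag{8}$$

Consider the switches through $e$ whose other three pairs are usable. At any state, exactly $R1_e-Z_e$ of them remove $e$, and exactly $(1-1_e)(r_e-Y_e)$ of them create $e$. Let $\alpha_e^-$ and $\alpha_e^+$ be the $\nu$-expectations of these two counts.

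They are the sums of $\mu(G)f(G)$ and of $\mu(G)f(G')$ over the same set of adjacent pairs $(G,G')$. So they are equal when $f=1$. In general, subadditivity gives
$$\Psi(\alpha_e^-,\alpha_e^+)\le\mathcal I_e,\tag{9}$$
where $\mathcal I_e$ is the part of $\mathcal I=\mathcal I(f)$ due to switches through $e$. Note that $\sum_e\mathcal I_e=4\mathcal I$.

Put
$$b_e=\frac{\nu_e-\mu_e}{\nu_e+\mu_e},\qquad T=\sum_eb_e^2(\nu_e+\mu_e),\qquad X=\sum_eb_e\,\frac{Z_e-(1-1_e)Y_e}{R+r_e}.$$
Subtracting the two counts and comparing their expectations under $\nu$ and $\mu$ gives
$$T=\sum_eb_e(\nu_e-\mu_e)=\sum_eb_e\frac{\alpha^-_e-\alpha^+_e}{R+r_e}+\mathbb E_\nu X-\mathbb EX .\tag{10}$$
By (9) and $\alpha_e^-\le R\nu_e$, we have $|\alpha_e^--\alpha_e^+|\le\sqrt{R\nu_e\mathcal I_e}+\mathcal I_e/4$. The last sum in (10) is therefore at most
$$2\sqrt{T\mathcal I/R}+\mathcal I/R\le T/4+5\mathcal I/R .\tag{11}$$

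*Step 3: $X$ has small gradient.* For $h\in G$, write $\partial_hX(G)=X(G)-X(G-h)$. We claim that for every subgraph $G$ of a state,
$$|\partial_hX|\le C,\qquad\sum_{h\in G}(\partial_hX)^2\le C\theta\sum_eb_e^2(p_e+1_e).\tag{12}$$
The quantity $|\partial_h(Z_e-(1-1_e)Y_e)|$ is at most the sum of the following four nonnegative matrices $W_{eh}$.

| $W_{eh}$ | bound on $\sum_hW_{eh}$ | bound on $\sum_eW_{eh}/(R+r_e)$ |
|---|---|---|
| $\partial_hZ_e$ | $C\theta R\,1_e$ | $C$ |
| $Y_e$, for $h=e$ | $C\theta(R+r_e)1_e$ | $C$ |
| $\partial_hY_e$, for heavy $h\ne e$ | $2\theta r_e$ | $C$ |
| $\partial_hY_e$, for non-heavy $h\ne e$ | $3r_e$ | $C\theta$ |

Here are the verifications.

- In the first line, each counted $(x,y)$ depends on at most four edges, so (8) gives the row bound. A fixed $h$ affects $O(R)$ triples $(e,x,y)$ in the role of $uv$ or $xy$. In the role of $ux$ or $vy$, it matters only if it is not heavy, and then it affects $O(r_h)=O(\theta R)$ triples.
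- The second line follows from (8).
- In the third line, a heavy $h$ matters only as $ux$ or $vy$. The row bound follows from (7). The number of affected triples is at most $2\sum_vr_v=2R$.
- In the fourth line, each counted $(x,y)$ depends on at most three edges. As $xy$, the edge $h$ affects $O(r_h)=O(\theta R)$ triples. As $ux$, it affects only triples for which the edge $vy$ is heavy or $y\in N^*(x)\cup H(x)$. There are $O(\theta R+J)$ of these. The role $vy$ is symmetric.

Applying Cauchy–Schwarz to each matrix proves (12).

*Step 4: concentration of $X$.* Let $0<\lambda\le\lambda_0:=132$. By (12), a switch changes $X$ by $O(1)$. Repeating the first double count of Lemma 4(ii) with weights $e^{\lambda X}$ gives
$$\mathbb E[1_ee^{\lambda X}]\le Cp_e\,\mathbb Ee^{\lambda X}.$$

For adjacent states $G,G'$, compare both with $G\cap G'=G-h-h'$. We have $X(G)-X(G\cap G')=\partial_hX(G)+\partial_{h'}X(G-h)$, and each pair $\{h,h'\}$ is removed by at most two switches. Using (12) and $\sum b_e^2p_e\le2T$, we obtain
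$$\mathcal E(e^{\lambda X/2})\le C\lambda^2R\theta\;\mathbb E\Big[e^{\lambda X}\sum_eb_e^2(p_e+1_e)\Big]\le C\lambda^2R\theta T\;\mathbb Ee^{\lambda X}.$$
Proposition 6 now gives, by Herbst's argument,
$$\frac{d}{d\lambda}\Big(\frac1\lambda\log\mathbb Ee^{\lambda X}\Big)=\frac{\operatorname{Ent}(e^{\lambda X})}{\lambda^2\,\mathbb Ee^{\lambda X}}\le C\theta T\log R .$$
Integrate up to $\lambda_0$ and apply (2). Since $\theta\log R\le C_1^{-1/2}$, for $C_1$ large we get $\mathbb E_\nu X-\mathbb EX\le\operatorname{Ent}f/\lambda_0+T/4$. With (10) and (11), this yields
$$T\le10\,\mathcal I/R+\operatorname{Ent}f/66 .\tag{13}$$

*Step 5: from $T$ to $F$.* Let $\Phi(x)=x\log x-x+1$. Since $\sum\nu_e=\sum\mu_e$, we have $F=\sum_e\mu_e\Phi(\nu_e/\mu_e)$. As $\Phi(x)\le(x-1)^2$, the terms with $\nu_e\le32\mu_e$ contribute at most $33T$.

If $\nu_e>32\mu_e$, then $p_e\le1/16$, so $\alpha_e^+\le r_e\le4R\mu_e$. Also $\alpha_e^-\ge R\nu_e/2$ by (8). Then (9) gives $\mathcal I_e\ge cR\nu_e\log(\nu_e/\mu_e)$. Hence $F\le33T+C\mathcal I/R$, and (13) finishes the proof. ∎

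*Proof of Proposition 8.* Let $\sigma_k$ be the least constant such that $\operatorname{Ent}f\le(\sigma_k/k)\,\mathcal I(f)$ in all systems of size $2k$. Put $k_0=\lceil m/\log^2M\rceil$. Proposition 6 gives $\sigma_{k_0}\le C\log M$, and Lemma 9 applies for $k_0<k\le m$.

Normalize $\mathbb Ef=1$, and let a superscript $e$ denote conditioning on $e\in G$. Then
$$\sum_e\mu_e\operatorname{Ent}^ef=k\operatorname{Ent}f-F,\qquad\sum_e\mu_e\,\mathcal I^e(f)=(k-2)\,\mathcal I(f).$$
The second identity holds because adjacent states share $k-2$ edges. Hence
$$(k-\tfrac12)\operatorname{Ent}f\le\Big(\frac{k-2}{k-1}\,\sigma_{k-1}+\frac Ck\Big)\mathcal I(f),$$
and so
$$\sigma_k\le\Big(1-\frac1{2k-1}\Big)\sigma_{k-1}+\frac{2C}{2k-1}.$$
Iterating gives $\sigma_m\le2C+\sigma_{k_0}\sqrt{(k_0+1)/(m+1)}=O(1)$. ∎

## 6. Dense regular graphs

For $d$-regular graphs, $M=dn$ and $J=d^2$. To prove (3) in case (a), we may therefore assume that $n$ is large and
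$$\log^{-5}n\le p:=d/(n-1)\le\tfrac12 .$$

For distinct vertices $x,y$ of any graph, put $q(x,y)=|N(x)\cap N(y)|+1_{xy}$. With $N[y]=N(y)\cup\{y\}$, we have $|N(x)\setminus N[y]|=\deg(x)-q(x,y)$. Call a $d$-regular graph *separated* if $q(x,y)\le0.995d$ for all $x\ne y$.

### 6.1 Burn-in

**Lemma 10.** *From any initial state and at any time $t\ge1/M$, the continuous-time chain is separated with probability at least $1-e^{-cd}$.*

*Proof.* Fix $x\ne y$ and let $\zeta=d-q(x,y)$. A switch through $x$ replaces $xz,wv$ by $xw,zv$. Given $v\ne x$, there are $n_v=|N(v)\setminus N[x]|$ choices of $w$. By regularity there are equally many choices of $z$. Since $\sum_vn_v=d(n-1-d)$, the number of these switches is $\sum_vn_v^2\ge d^2n/5$.

Suppose $\zeta\le d/100$. Such a switch increases $\zeta$ by one if $z\in N(y)$ and $w\notin N[y]$. This excludes at most $(\zeta+1)(dn+d^2)$ switches, leaving at least $d^2n/6$.

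A switch that decreases $\zeta$ must create $xy$, or an edge from $x$ to $N(y)\setminus N[x]$, or an edge from $y$ to $N(x)\setminus N[y]$. There are at most $(2\zeta+1)d^2\le0.011d^2n$ such switches. No switch decreases $\zeta$ by more than two.

Thus $\phi=2^{-\zeta}$ satisfies, at every state,
$$-L\phi\le-\frac{dM}{20}\,\phi+4M^22^{-d/100}.$$
For $t\ge1/M$ this gives $e^{-tL}\phi\le e^{-d/20}+80n2^{-d/100}$. Apply Markov's inequality at level $2^{-d/200}$, and a union bound over $x,y$. ∎

### 6.2 The information in one neighbourhood

Let $n^{c_0}\le k\le n$, where the constant $c_0>0$ is fixed in §6.3. Then $1/p$ and $\log n$ are $k^{o(1)}$. Call a graphical sequence $\mathbf r$ on $k$ vertices *balanced* if $|r_x-pk|\le\sqrt k\log n$ for all $x$.

We use the enumeration theorem of McKay–Wormald [MW] and Liebenau–Wormald [LW, Corollary 1.5]. Consider even-sum sequences on $k$ vertices with mean $\bar r$, and put $r^*=\min(\bar r,k-1-\bar r)$. Suppose that $kr^*\to\infty$ and $\max|r_x-\bar r|=o(k^\epsilon\sqrt{r^*})$, for a certain absolute $\epsilon>0$. Then, uniformly,
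$$|\Omega(\mathbf r)|\sim\sqrt2\,\exp\Big(\frac14-\frac{\gamma^2}{4\varrho^2(1-\varrho)^2}\Big)\big(\varrho^\varrho(1-\varrho)^{1-\varrho}\big)^{\binom k2}\prod_x\binom{k-1}{r_x},$$
where $\varrho=\bar r/(k-1)$ and $\gamma=(k-1)^{-2}\sum_x(r_x-\bar r)^2$.

Suppose that all $r_x=pk+O(\sqrt k\log n)$, and fix a vertex $i$. Apply the formula to the sequences left by deleting $i$ when $N(i)=S$. Here $\varrho$ does not depend on $S$, while $\gamma=O(\log^2n)$ varies by at most $k^{-1/2+o(1)}$. So the law $\pi$ of $N(i)$ satisfies, uniformly over $r_i$-sets $S$,
$$\pi(S)\sim\pi'(S),\qquad\pi'(S)\propto\prod_{x\in S}w_x,\qquad w_x=\frac{r_x}{k-1-r_x}.\tag{14}$$
All ratios $w_x/w_y$ are $1+O(k^{-1/2+o(1)})$.

The law $\pi'$ is strongly Rayleigh, so it is negatively associated [BBL]. It also satisfies the entropy inequality of Cryan, Guo and Mousa [CGM]: if $S^-$ is $S$ with a uniformly random element removed, then
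$$\operatorname{Ent}_{\pi'}g\le r_i\,\mathbb E_{\pi'}\operatorname{Ent}_{\pi'}(g\mid S^-).\tag{15}$$

**Lemma 11.** *Let $\mathbf r$ be balanced, let $\nu=f\mu$ be a probability law on $\Omega(\mathbf r)$ with $f>0$, and put $g(S)=\mathbb E[f\mid N(i)=S]$. Then*
$$\operatorname{Ent}_\pi g\le\frac{C}{pk^2}\,\mathcal I_i+k^{-3+o(1)}\sum_{x\ne y}D_{xy}+k^2\big(\nu(\mathcal B)+e^{-\sqrt k}\big).$$
*Here:*

- *$\mathcal I_i$ is the part of $\mathcal I(f)$ due to switches through $i$;*
- *for $x,y\neq i$, $D_{xy}$ is the conditional relative entropy of $(N(x),N(y))$ given $N(i)$, under $\nu$ with respect to $\mu$;*
- *$\mathcal B$ is the event that some $q(x,y)$ exceeds $q^*:=0.996pk$.*

*Proof.* Let $\Psi^*(a,b)=\min\{\Psi(a,b),\ (\sqrt a-\sqrt b)^2\log k\}$.

*Step 1: reduction to exchanges.* We show that
$$\operatorname{Ent}_\pi g\le\frac Ck\sum_S\pi(S)\sum_{x\in S,\ y\notin S\cup\{i\}}\Psi^*\big(g(S),g(S-x+y)\big).\tag{16}$$
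Given $S^-$, each possible missing element $x$ has $\pi'$-probability in $[1/(2k),4/k]$. Normalize $g_x=g(S^-+x)$ to have conditional mean 1, so that $g_x\le2k$. Let $y$ be an independent copy of $x$.

If $g_x\ge4$ and $g_y\le2$, then $\Phi(g_x)\le C\Psi^*(g_x,g_y)$. The event $g_y\le2$ has probability at least $1/2$. If $g_x<4$, then $\Phi(g_x)\le C(\sqrt{g_x}-1)^2$, and we have
$$\mathbb E(\sqrt{g_x}-1)^2\le\mathbb E(\sqrt{g_x}-\sqrt{g_y})^2\le\mathbb E\Psi^*(g_x,g_y).$$
So the conditional entropy is at most $C\,\mathbb E\Psi^*(g_x,g_y)$. Now (16) follows from (14), (15), and the perturbation bound $\operatorname{Ent}_\pi g\le\max(\pi/\pi')\operatorname{Ent}_{\pi'}g$.

*Step 2: a triangle inequality.* If $a'\le2a$ and $b'\le2b$, then
$$\Psi^*(a,b)\le C\Psi(a',b')+C\log k\,\big[(\sqrt a-\sqrt{a'})^2+(\sqrt b-\sqrt{b'})^2\big].\tag{17}$$
To see this, assume $a\ge b$. If $a\le16b$, use $\Psi(a,b)\le C(\sqrt a-\sqrt b)^2$ and the ordinary triangle inequality. If $a'<a/2$, use $\Psi^*(a,b)\le a\log k$. In the remaining case, $\Psi(a',b')\ge\frac38a\log\frac a{4b}\ge\frac3{16}\Psi(a,b)$.

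*Step 3: concentration.* Fix $S$ and $S'=S-x+y$, and write $q=q(x,y)$. Condition $\mu$ on $N(i)=S$ and on $N(y)$. Apply (14) to the vertex $x$ in the graph on the remaining $k-2$ vertices. The inclusion probabilities under $\pi'$ are $p+O(k^{-1/2+o(1)})$. Hoeffding's inequality for negatively associated variables therefore gives
$$\mu\big(|q-p^2k|>\xi\ \big|\ S\big)\le4\exp\big(-\xi^2/k^{1+o(1)}\big)\qquad(\xi>0).\tag{18}$$
The same holds given $S'$. Since $p\le1/2$, the event $A=\{q\le q^*\}$ fails with conditional probability at most $e^{-\sqrt k}$.

Define
$$Z=\frac{r_y-\min(q,q^*)}{r_x-\min(q,q^*)} .$$
The denominator is at least $0.003pk$, and $|r_x-r_y|\le2\sqrt k\log n$. So $Z=1+o(1)$, and $Z$ is a $k^{-3/2+o(1)}$-Lipschitz function of $q$. By (18), $Z$ is conditionally sub-Gaussian with variance proxy $k^{-2+o(1)}$. Optimizing (2) gives
$$\big(\mathbb E_\nu[Z\mid S]-\mathbb E[Z\mid S]\big)^2\le k^{-2+o(1)}D_{xy}(S),\tag{19}$$
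where $D_{xy}(S)$ is the relative entropy of $(N(x),N(y))$ given $N(i)=S$.

*Step 4: transport along switches.* A switch that changes $N(i)$ from $S$ to $S'$ replaces $ix,yz$ by $iy,xz$, and it preserves $q$. Each graph with $N(i)=S$ has $r_y-q$ such switches. Each graph with $N(i)=S'$ has $r_x-q$ reverse switches. Give each switch the weight $1_A/(r_x-q)\le C/(pk)$.

The weighted sums of $\mu f$ over the two ends of these switches are $\pi(S')a'$ and $\pi(S')b'$, where
$$a'=\frac{\pi(S)}{\pi(S')}\,g(S)\,\mathbb E_\nu[Z1_A\mid S],\qquad b'=g(S')\,\nu(A\mid S').$$
By subadditivity, $\pi(S')\Psi(a',b')$ is at most $C/(pk)$ times the part of $\mathcal I_i$ due to these switches.

When $f=1$ the two sums agree, so $\pi(S')/\pi(S)=\mathbb E[Z\mid S]+O(e^{-\sqrt k})$. Put $a=g(S)$ and $b=g(S')$. Then $a'\le2a$ and $b'\le b$, and (19) gives
$$(\sqrt a-\sqrt{a'})^2\le Ca\big(k^{-2+o(1)}D_{xy}(S)+\nu(\mathcal B\mid S)+e^{-\sqrt k}\big),$$
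$$(\sqrt b-\sqrt{b'})^2\le b\,\nu(\mathcal B\mid S').$$
Insert these bounds into (17), and then into (16). Since $\pi(S)g(S)=\nu(N(i)=S)$ and $\pi(S')\sim\pi(S)$, the lemma follows. ∎

### 6.3 Exposing the vertices in random order

Amanatidis and Kleer [AK] proved polynomial mixing for all sequences on $k$ vertices with
$$(r_{\max}-r_{\min}+1)^2\le4r_{\min}(k-r_{\max}-1).$$
The log-Sobolev constant is at least $c/\log|\Omega(\mathbf r)|$ times the spectral gap [DS, Corollary A.4]. So there is an absolute constant $C_2$ such that $\operatorname{Ent}f\le k^{C_2}\mathcal I(f)$ for these sequences. They include the balanced ones. Fix $c_0=1/(C_2+4)$ and $k_0=\lceil n^{c_0}\rceil$.

Let $\nu=f\mu$ be a probability law on $d$-regular graphs, with $f>0$. Take an independent uniformly random ordering $v_1,\dots,v_n$ of the vertices, and let $U_k=\{v_1,\dots,v_k\}$. Let $\mathcal F_k$ be generated by the status of all pairs not contained in $U_k$. Under $\mu$, given $\mathcal F_k$, the graph $G[U_k]$ is uniform with its degree sequence.

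Let $e_k$ be $\mathbb E\operatorname{Ent}(f\mid\mathcal F_k)$, averaged over the ordering. Then $e_n=\operatorname{Ent}f$. By the chain rule, $\delta_k=e_k-e_{k-1}\ge0$ is the averaged conditional relative entropy of $N(v_k)$ given $\mathcal F_k$.

Fix $G$ and $k\ge k_0$. By Hoeffding's inequality for sampling without replacement, $G[U_k]$ has a balanced degree sequence except with probability $e^{-\log^2n}$. If $G$ is separated, then $G[U_k]\in\mathcal B$ also has probability at most $e^{-\log^2n}$. Put
$$\eta=\nu(\text{not separated})+e^{-\log^2n}.$$

On balanced atoms of $\mathcal F_k$, apply Lemma 11 with $i=v_k$. On the other atoms, bound the relative entropy by $n^2$. Then average with respect to $\nu$ and the ordering. A given switch lies in $U_k$ and passes through $v_k$ with probability at most $4k^3/n^4$. The average of $D_{xy}$ over $x,y$ and over all atoms is $\delta_{k-1}+\delta_{k-2}$. Therefore, for $k>k_0$,
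$$\delta_k\le\frac{Ck}{pn^4}\,\mathcal I(f)+\frac14(\delta_{k-1}+\delta_{k-2})+n^3\eta .$$
Similarly, the polynomial bound gives
$$e_{k_0}\le k_0^{C_2}(k_0/n)^4\,\mathcal I(f)+n^2\eta\le Cn^{-3}\,\mathcal I(f)+n^2\eta .$$
Summing and absorbing the $\delta$ terms, we obtain
$$\operatorname{Ent}f\le\frac CM\,\mathcal I(f)+n^5\eta .$$

Apply this to $f_t$ for $t\ge1/M$, using Lemma 10. It gives
$$\operatorname{Ent}f_t\le Cn^2e^{-cMt}+e^{-\frac12\log^2n}.$$
Pinsker's inequality now proves (3) for $t\le t_1:=\log^2n/M$. The inequality $\mathrm{tv}(t+t_1)\le2\,\mathrm{tv}(t)\,\mathrm{tv}(t_1)$ extends it to all $t$, with a smaller $c$. This completes the upper bound in Theorem 1.

## 7. The lower bound in Theorems 1 and 2

Assume either case (a) or $M\ge CJ$. In both cases we have shown that the gap of $L$ is at least $cM$.

We also have $\sum_e\operatorname{Var}(1_e)=m-\sum_e\mu_e^2\ge m/2$. In case (a) this holds because $\mu_e\le1/2$. Otherwise, (7) and Lemma 4(ii) give $\sum_e\mu_e^2\le3\theta m$, where $\theta=\sqrt{J/M}$.

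Since $\sum_e\mathcal E(1_e)\le mM$, Jensen's inequality for the spectral measure gives
$$\sum_e\operatorname{Cov}(1_e,e^{-tL}1_e)\ge\frac m2e^{-2Mt}.$$
So for each $t$ there is a state $G_0$ such that $W(G)=|G\cap G_0|$ satisfies
$$e^{-tL}W(G_0)-\mathbb EW\ge\frac m2e^{-2Mt}.\tag{20}$$
The gap gives $\operatorname{Var}_\mu W\le CM$. It remains to bound the variance at time $t$.

Give $e=uv$ the weight $\omega_e=4$ if $d_ud_v>M$, and $\omega_e=1$ otherwise. Let $\operatorname{dist}(G,G')=\omega(G\triangle G')$. Couple two copies of the chain so that switches disjoint from $G\triangle G'$ are performed together and all others separately. A separate switch $s$ changes the distance by at most
$$\sum_{e\in s\cap(G\triangle G')}(\omega(s)-2\omega_e).$$

Fix $e\in G\triangle G'$ and one of the two copies. At most $M$ available switches contain $e$, unless $e$ is absent and has weight 4. That exception does not occur in case (a). When it does occur, (8) shows that at least $(1-6\theta)r_e$ of the at most $r_e$ switches creating $e$ have $\omega(s)-2\omega_e=-1$. The rest have $\omega(s)-2\omega_e\le8$, so the total is negative.

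The drift of the distance is thus at most $32M\operatorname{dist}$. It follows that $|\ell_se^{-tL}W|\le16e^{32Mt}$.

At time $\tau\le t$, the martingale $e^{-(t-\tau)L}W(G_\tau)$ has jumps of at most this size, at total rate at most $M^2$. Hence $\operatorname{Var}W(G_t)\le CtM^2e^{64Mt}$. Take $t=\log M/(100M)$. The variance is then $O(M^{1.64}\log M)$, while the squared difference in (20) is at least $cM^{1.96}$. By Chebyshev's inequality, $\mathrm{tv}(t)=1-o(1)$. Now (1) gives $t_{\rm mix}(1/4)\ge cm\log m$.

This completes the proofs of Theorems 1 and 2. ∎

## 8. Proof of Theorem 3

Here $J\le\Delta^2=m^{o(1)}$. We show that $e^{-tL}$ has cutoff at time $\log m/M$.

This suffices by a theorem of Chen and Saloff-Coste [CS, Theorem 3.1]: cutoff of $e^{-t(I-Q)}$ at times $t_n\to\infty$ implies cutoff of $\frac13I+\frac23Q$ at times $\frac32t_n$. Since $L=2a(I-Q)$, the chain $P$ then has cutoff at $3a\log m/M\sim\frac34m\log m$.

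Fix $\epsilon\in(0,1/2)$.

**Lower bound.** Let $U_t$ count the initial edges that have never been removed, and stop when $U_t\le m^\epsilon$. Each edge is removed at rate at most $M$, and $U_t$ drops by at most 2 in a jump. So $1/U_t$ has drift at most $(1+o(1))M/U_t$.

At $t=(1-2\epsilon)\log m/M$, the stopped process therefore has $\mathbb E[1/U_t]\le m^{-2\epsilon+o(1)}$. Hence $U_t>m^\epsilon$ with probability $1-o(1)$. Under $\mu$, Lemma 4(ii) shows that the expected number of initial edges present is at most $\Delta^2=o(m^\epsilon)$. Thus $\mathrm{tv}(t)\to1$.

**Upper bound.** We compare with the pairing model in relative entropy. An estimate of this kind is also used in [R].

Give each vertex $v$ a set of $d_v$ half-edges. The *free process* on perfect matchings of the $M$ half-edges performs each of the $m(m-1)$ re-pairings of two pairs at rate 1. Let $\pi$ be its uniform stationary law, and let $\kappa_t$ be its law at time $t$, started from a pairing that represents $G_0$.

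By [DH], its eigenvalues are indexed by the partitions $\lambda$ of $m$. They equal
$$\gamma_\lambda=m(m-1)-\sum_j\lambda_j(\lambda_j-j)\ \ge\ m^2-\sum_j\lambda_j^2,$$
with multiplicity the number of standard Young tableaux of shape $2\lambda$.

If $\lambda_1=m-k$, then $\gamma_\lambda\ge\max\{mk,\,2k(m-k)\}$. Choosing the entries below the first row bounds the total multiplicity of these eigenvalues by $\binom{2m}{2k}(2k-1)!!\le(2m^2)^k/k!$. At $t=(1+\epsilon)\log m/M$, transitivity therefore gives
$$\|\kappa_t/\pi\|_{L^2(\pi)}^2\le\sum_{k\le\epsilon m/2}\frac{2^k}{k!}+\sum_{k>\epsilon m/2}\Big(\frac{4e}{\epsilon m^\epsilon}\Big)^k\le e^2+o(1).$$

The switch chain is the projection of the process that suppresses every re-pairing which is not an available switch. Let $\tilde\nu_t$ be the law of this process. By (4), the suppressed moves have total rate $O(mJ)$.

The relative entropy of the two path laws is the expected time integral of the suppressed rate. So $D(\tilde\nu_t\|\kappa_t)\le CmJt$. By (2),
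$$D(\tilde\nu_t\|\pi)\le2D(\tilde\nu_t\|\kappa_t)+\log\|\kappa_t/\pi\|_{L^2(\pi)}^2\le CJ\log m .$$
The projection of $\pi$ gives the same mass, at most $\mu(G)$, to every simple graph $G$. Hence $\operatorname{Ent}f_t\le CJ\log m=m^{o(1)}$.

By Proposition 8, a further time $\epsilon\log m/M$ multiplies the entropy by at most $m^{-c\epsilon}$. Pinsker's inequality gives $\mathrm{tv}((1+2\epsilon)\log m/M)\to0$. ∎
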